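\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[Sinkhorn's algorithm under a lower Ricci bound]{The optimal contraction rate of Sinkhorn's algorithm under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed manifold, $C/\e$ steps of Sinkhorn's algorithm with regularization $\e$ halve Hilbert's projective distance. The order in $\e$ is optimal. One marginal is arbitrary, and $C$ depends only on the dimension, the diameter, a lower bound of the Ricci curvature and two-sided bounds on the density of the other marginal. Rates of the same order are obtained on non-convex domains and, for the dual gap, with any number of marginals. The proof uses a one-sided bound on the Laplacian of the cost, an integral argument and Nash iteration.
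\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold of dimension $n\ge2$, and let $m$ be its volume measure, normalized to have mass one. We fix a probability measure
\begin{equation}\label{mu}
\mu=\rho\, m,\qquad \sup\rho\le\Lambda\inf\rho,
\end{equation}
a second probability space $(Y,\nu)$, a bounded measurable cost $c:M\times Y\to\R$ and a number $\e>0$. For bounded functions $\varphi$ on $M$ and $\psi$ on $Y$, put
\begin{equation}\label{transform}
\varphi^c(y)=-\e\ln\int_M e^{(\varphi(x)-c(x,y))/\e}d\mu(x),\qquad
\psi^c(x)=-\e\ln\int_Y e^{(\psi(y)-c(x,y))/\e}d\nu(y).
\end{equation}
Sinkhorn's algorithm is the iteration
\[
\varphi_{k+1}=S\varphi_k,\qquad S\varphi=(\varphi^c)^c .
\]
The measure $e^{(\varphi_k+\varphi_k^c-c)/\e}\mu\otimes\nu$ has marginals $r_k\mu$ and $\nu$, where
\begin{equation}\label{rk}
r_k=e^{(\varphi_k-\varphi_{k+1})/\e}.
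\end{equation}
At a fixed point of $S$ this measure is the entropic optimal transport plan between $\mu$ and $\nu$. The algorithm is the standard way of computing optimal transport \cite{Cu}, and for that purpose $\e$ has to be small.

There are three customary ways to measure the error after $k$ steps. The first is the size of $r_k-1$. The second is Hilbert's projective distance $\osc(\varphi_k-\varphi_*)$ to a fixed point $\varphi_*$. The third is the dual gap $\delta_k$, the amount by which $\int\varphi_k\,d\mu+\int\varphi_k^c\,d\nu$ falls short of its value at $\varphi_*$. The classical theory \cite{FL,CGP} shows that $S$ contracts Hilbert's distance by a factor $1-e^{-C/\e}$, which allows exponentially many steps.

In 2024 Chizat, Delalande and Va\v skevi\v cius obtained a polynomial rate in the Euclidean space. Their result contains the following statement.

\begin{theorem}[\cite{CDV}]\label{thCDV}
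Let $M$ be a convex body in $\R^n$, let $\mu$ satisfy \eqref{mu}, let $\nu$ be compactly supported in $\R^n$ and let $c$ be smooth. Then there is a constant $C$ such that for $0<\e\le1$,
\[
\delta_k\le(1-\e^2/C)^k\,\delta_0 .
\]
If $\mu$ is log-concave and $c(x,y)=-\langle x,y\rangle$, then $\e^2$ can be replaced by $\e$.
\end{theorem}

The proof rests on the Pr\'ekopa--Leindler inequality, so it uses the convexity of the domain and an upper bound on the Hessian of the cost. Chiarini, Conforti, Greco and Tamanini \cite{CCGT} derived exponential convergence from upper bounds on the Hessians of the iterates. They reached the order $\e$ for log-concave marginals with unbounded support, and they also treated examples on compact manifolds. For regular data, Berman \cite{Be} showed that the algorithm approximates a parabolic Monge--Amp\`ere equation with time step $\e$. Sublinear bounds under weak assumptions can be found in \cite{GN}. For more than two marginals, Carlier \cite{Ca} proved exponential convergence, again with a factor $1-e^{-C/\e}$.

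A closely related line of work concerns the stability of optimal transport. Kitagawa, Letrouit and M\'erigot \cite{KLM} proved a strong concavity estimate for the regularized dual functional on small balls of a manifold, using Hessian bounds. Han and Zhu \cite{HZ1,HZ2} obtained estimates of this kind, first in $L^1$ and then in $L^2$, under a lower Ricci bound, by regularizing with the heat kernel.

The results above on the algorithm leave open whether the order $\e$ is the general rule, with no convexity of the space or the measures and no regularity of the transport map. On a manifold the two costs of main interest are
\begin{equation}\label{costs}
c(x,y)=\tfrac12d^2(x,y)\qquad\text{and}\qquad c(x,y)=-\e\ln H(x,y,\e/2),
\end{equation}
where $H$ is the heat kernel with respect to $m$. The second one gives Schr\"odinger's original problem, and it is widely used for computations on surfaces \cite{So}. We answer the question for both.

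\begin{theorem}\label{thmain}
Let $M$ be closed, with $\Ric\ge-K$, $K\ge0$, and diameter at most $D$. Let $\mu$ satisfy \eqref{mu}, let $\nu$ be any Borel probability measure on $Y=M$, and let $c$ be one of the costs \eqref{costs}. There are positive constants $\kappa$ and $C$, depending only on $n,K,D,\Lambda$, such that for all $0<\e\le1$, all $k\ge1$ and all bounded $\varphi_0,\tilde\varphi_0$,
\begin{align}
\|r_k-1\|_{L^2(\mu)}&\le(1+\kappa\e)^{-1}\|r_{k-1}-1\|_{L^2(\mu)},\label{A}\\
\|r_k-1\|_{L^\infty}&\le C(k\e)^{-n}e^{-k\e/C}\|r_0-1\|_{L^1(\mu)},\label{B}\\
\osc(S^k\varphi_0-S^k\tilde\varphi_0)&\le2e^{-k\e/C}\osc(\varphi_0-\tilde\varphi_0).\label{C}
\end{align}
If $K=0$ and $c=\frac12d^2$, one can take $\kappa^{-1}=(n+2)\Lambda D^2$.
\end{theorem}

Since $\|r_0-1\|_{L^1(\mu)}\le2$, estimate \eqref{B} makes $r_k$ uniformly close to $1$ after $O(1/\e)$ steps, whatever the starting point.

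The proof applies in a wider setting. From now on we also allow $M$ to be the closure of a relatively compact connected Lipschitz domain in a Riemannian manifold. We assume that there are $L>0$ and $A\ge0$ such that, for every $y\in Y$,
\begin{equation}\label{H}
c(\cdot,y)\ \text{is $L$-Lipschitz},\qquad \Delta c(\cdot,y)\le A,
\end{equation}
the latter in the sense of distributions in the interior of $M$. By the Poincar\'e, Sobolev and trace inequalities in $W^{1,1}$, there are $h,\sigma>0$ and $\tau\ge0$ with
\begin{equation}\label{iso}
h\int_MF\,dm\le\int_M|\nabla F|\,dm,\quad
\|F\|_{L^{\frac n{n-1}}(m)}\le\sigma\int_M|\nabla F|\,dm,\quad
\int_{\partial M}F\le\tau\int_M|\nabla F|\,dm
\end{equation}
for all Lipschitz $F\ge0$ such that $m(\{F>0\})\le\frac12$. We take $\tau=0$ if $M$ is closed.

\begin{theorem}\label{thgen}
Assume \eqref{mu} and \eqref{H}, and let $(Y,\nu)$ be arbitrary. Then \eqref{A} holds for all $\e>0$ with
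\begin{equation}\label{kappa}
\kappa=\frac{h^2}{4\Lambda\,\big(A+(1+\tau)hL\big)}.
\end{equation}
For $0<\e\le1$, \eqref{B} and \eqref{C} hold with $C=C(n,\Lambda,A,L,h,\sigma,\tau)$.
\end{theorem}

Our last result concerns the dual gap, and it costs little to prove it for several marginals. Let $\mu_0=\nu$, let $\mu_1,\dots,\mu_N$ be probability measures on $M$, and let $c$ be bounded and measurable on $Y\times M^N$. For bounded functions $u=(u_0,\dots,u_N)$ of one variable each, set
\[
J(u)=\sum_{i=0}^N\int u_i\,d\mu_i-\e\ln\int e^{(u_0+\dots+u_N-c)/\e}\,d\mu_0\cdots d\mu_N .
\]
One sweep of the algorithm replaces $u_i$ by $(\sum_{j\ne i}u_j)^c$ for $i=1,\dots,N,0$, in this order. The transform is defined as in \eqref{transform}, with integration against $\bigotimes_{j\ne i}\mu_j$. Let $\delta_k$ be the difference between $\sup J$ and the value of $J$ after $k$ sweeps. The case $N=1$ is the algorithm considered so far.

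\begin{theorem}\label{thmulti}
Suppose that $\mu_1,\dots,\mu_N$ satisfy \eqref{mu}, and that $c$ satisfies \eqref{H} in each of the $N$ variables from $M$ when the remaining variables are fixed. Let $D$ be the diameter of $M$ and $\Gamma=\kappa^{-1}+LD$, with $\kappa$ as in \eqref{kappa}. Then for all $\e>0$ and $k\ge0$,
\[
\delta_{k+1}\le\Big(1-\frac{\e}{2\e+36N^3\Gamma}\Big)\delta_k .
\]
\end{theorem}

In particular $\e^2$ can always be replaced by $\e$ in Theorem \ref{thCDV}, and the domain there need not be convex.

The order $\e$ cannot be improved on any closed manifold. Take $\mu=\nu=m$ and the heat kernel cost. Then $S0=0$ and the derivative of $S$ at $0$ is $e^{\e\Delta}$. So the factor in \eqref{C} is at least $e^{-\lambda_1k\e}$, where $\lambda_1$ is the first positive eigenvalue of $-\Delta$. On a flat torus with $\mu=\nu=m$, the derivative is a twofold convolution with the probability density proportional to $e^{-c/\e}$. Its eigenvalue on the lowest Fourier mode is $1-O(\e)$ for $c=\frac12d^2$, and $1-O(\e^2)$ for $c=d$. The last example shows that the bound on $\Delta c$ cannot be dropped from \eqref{H}. We check in the appendix that the power $n$ in \eqref{B} is also optimal in Theorem \ref{thgen}.

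We now describe the proof. One might try to improve the classical pointwise estimate for a single step, but this is impossible. If a function $f$ with $|f|\le1$ equals $1$ and $-1$ on two fixed balls, then $e^{\e\Delta}$ reduces its oscillation by an exponentially small amount. Arguments based on convexity are not available either, since a Ricci bound controls only the trace of the Hessian of the cost, and only from one side.

We use an integral method instead. The density $r_k$ evolves by reversible Markov operators which change from step to step. This probabilistic reading of the algorithm is known; see \cite{DKPS,ADM}. Each operator has a gradient estimate involving a weight $q$, which can be as large as $1/\e$. As in Han and Zhu \cite{HZ1}, an integration by parts controls $q$ by means of the upper bound on $\Delta c$. We test this relation with the square of the unknown function and close the estimate as in Cheeger's inequality \cite{Ch}. The outcome is a Sobolev inequality with an explicit constant, valid for all the operators at once. It gives \eqref{A}, and Nash's method \cite{Na,DS} then gives \eqref{B}. The derivative of $S^k$ is a different Markov chain, and we obtain \eqref{C} by comparing the two chains in relative entropy.

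A few conventions will be used throughout. All functions are measurable, and $\osc f=\sup f-\inf f$. The distance $d$ and the diameter are intrinsic to $M$. Integrals over $\partial M$ refer to the surface measure divided by the volume of $M$. We write $\|\cdot\|_p$ for the norm of $L^p(\mu)$, $\|\cdot\|_{p\to p'}$ for the corresponding operator norms and $\Var_\mu$ for the variance. The constants $C,C_1,\dots$ never depend on $\e$, $k$, $\nu$ or the starting point, and $C$ may vary between occurrences.

\section{proof of Theorems \ref{thmain} and \ref{thgen}}

\begin{proof}
We show in the appendix that, in the setting of Theorem \ref{thmain}, \eqref{H} and \eqref{iso} hold with constants depending only on $n,K,D$. When $K=0$ and $c=\frac12d^2$ they hold with $A=n$, $L=D$, $h=2/D$, $\tau=0$, and then \eqref{kappa} reads $\kappa^{-1}=(n+2)\Lambda D^2$. It is therefore enough to prove Theorem \ref{thgen}, which we do in four steps.

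\medskip
{\it Step 1. A linear equation for the marginal density.}

Let $\psi$ be any bounded function on $Y$. Put
\[
\varphi=\psi^c,\qquad p(x,y)=e^{(\varphi(x)+\psi(y)-c(x,y))/\e},\qquad p_x=p(x,\cdot)\,\nu .
\]
Each $p_x$ is a probability measure, so the first marginal of $p\,\mu\otimes\nu$ is $\mu$. Denote its second marginal by $\nu_\psi$. The two conditional expectations are
\[
Qw(x)=\int_Yw\,dp_x,\qquad Q^*f(y)=\frac{\int_Mf(x)\,p(x,y)\,d\mu(x)}{\int_Mp(x,y)\,d\mu(x)} .
\]
They are adjoint to each other between $L^2(\nu_\psi)$ and $L^2(\mu)$, preserve means, and do not increase any $L^p$ norm. Thus $P=QQ^*$ is a self-adjoint Markov operator on $L^2(\mu)$. We call an operator \emph{admissible} if it arises in this way from some bounded $\psi$.

Let $\psi_k=\varphi_k^c$, and let $Q_k$, $Q_k^*$, $P_k$ be the operators belonging to $\psi_k$. In this case $p=e^{(\varphi_{k+1}+\psi_k-c)/\e}$. By \eqref{transform} and \eqref{rk},
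\[
\int_Mr_k\,p\,d\mu=\int_Me^{(\varphi_k+\psi_k-c)/\e}d\mu=1,\qquad \int_Mp\,d\mu=e^{(\psi_k-\psi_{k+1})/\e}.
\]
Hence $w_k:=Q_k^*r_k=e^{(\psi_{k+1}-\psi_k)/\e}$, and
\[
Q_kw_k=\int_Ye^{(\varphi_{k+1}+\psi_{k+1}-c)/\e}d\nu=e^{(\varphi_{k+1}-\varphi_{k+2})/\e}.
\]
In other words,
\begin{equation}\label{linear}
r_{k+1}=Q_kw_k=P_kr_k,\qquad \int_Mr_k\,d\mu=1 .
\end{equation}
The estimates in the next two steps hold for all admissible operators, so no further information on $\psi_k$ is needed.

\medskip
{\it Step 2. A Sobolev inequality and the $L^2$ bound.}

Fix $\psi$ as above and a bounded function $w$ on $Y$. By \eqref{transform} and \eqref{H}, $\varphi$ is $L$-Lipschitz. Define
\[
G=Qw,\qquad V(x)=\int_Y(w-G(x))^2dp_x,\qquad q(x)=\frac1\e\int_Y|\nabla c-\nabla\varphi|^2dp_x ,
\]
where all gradients are in the variable $x$. By the theorems of Rademacher and Fubini, for almost every $x$ the function $c(\cdot,y)$ is differentiable at $x$ for $\nu$-almost every $y$. At such points dominated convergence allows us to differentiate under the integral sign. We find
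\begin{equation}\label{grads}
\nabla\varphi=\int_Y\nabla c\,dp_x,\qquad \nabla p=\frac p\e(\nabla\varphi-\nabla c),\qquad
\nabla G=\frac1\e\int_Y(w-G)(\nabla\varphi-\nabla c)\,dp_x .
\end{equation}
The function $G$ is Lipschitz, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{gradG}
|\nabla G|^2\le\frac{qV}\e\qquad\text{a.e.}
\end{equation}

Next we estimate $q$ in the integral sense. For every Lipschitz $\zeta\ge0$ on $M$ and every $y$, \eqref{H} implies
\begin{equation}\label{weak}
-\int_M\langle\nabla c,\nabla\zeta\rangle\,dm\le A\int_M\zeta\,dm+L\int_{\partial M}\zeta .
\end{equation}
When there is a boundary, this follows by testing with $\zeta\min\{1,d(\cdot,\partial M)/s\}$ and letting $s\to0$. We take $\zeta=F\,p(\cdot,y)$, with $F\ge0$ Lipschitz, and integrate \eqref{weak} against $d\nu(y)$. By \eqref{grads},
\[
-\int_Y\langle\nabla c,\nabla(Fp)\rangle\,d\nu
=-\langle\nabla\varphi,\nabla F\rangle+\frac F\e\int_Y\langle\nabla c,\nabla c-\nabla\varphi\rangle\,dp_x
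=-\langle\nabla\varphi,\nabla F\rangle+Fq .
\]
Therefore
\[
\int_MFq\,dm\le A\int_MF\,dm+L\int_M|\nabla F|\,dm+L\int_{\partial M}F .
\]
If in addition $m(\{F>0\})\le\frac12$, then \eqref{iso} turns this into
\begin{equation}\label{trace}
\int_MFq\,dm\le B\int_M|\nabla F|\,dm,\qquad B=\frac Ah+(1+\tau)L .
\end{equation}

Let $a$ be a median of $G$ with respect to $m$, and let $F_\pm=((G-a)_\pm)^2$. Both functions are allowed in \eqref{iso} and \eqref{trace}. Using \eqref{gradG} and then \eqref{trace}, we get
\[
\begin{aligned}
\int_M|\nabla F_\pm|\,dm&\le2\Big(\int_MF_\pm\, q\,dm\Big)^{1/2}\Big(\frac1\e\int_{\{F_\pm>0\}}V\,dm\Big)^{1/2}\\
&\le2\Big(B\int_M|\nabla F_\pm|\,dm\Big)^{1/2}\Big(\frac1\e\int_{\{F_\pm>0\}}V\,dm\Big)^{1/2}.
\end{aligned}
\]
The sets $\{F_+>0\}$ and $\{F_->0\}$ are disjoint, so
\begin{equation}\label{BV}
\int_M\big(|\nabla F_+|+|\nabla F_-|\big)\,dm\le\frac{4B}\e\int_MV\,dm .
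\end{equation}
Since $F_++F_-=(G-a)^2$, the first inequality in \eqref{iso}, together with \eqref{mu} and $\kappa=h/(4\Lambda B)$, gives
\begin{equation}\label{poincare}
\kappa\e\Var_\mu(G)\le\int_MV\,d\mu .
\end{equation}
Put $2^\sharp=\frac{2n}{n-1}$. We have $\|G-\int G\,d\mu\|_{2^\sharp}\le2\|G-a\|_{2^\sharp}$ and $\sup\rho\ge1$. Hence \eqref{BV} and the second inequality in \eqref{iso} give
\begin{equation}\label{sobolev}
\Big\|G-\int_MG\,d\mu\Big\|_{2^\sharp}^2\le\frac{C_1}\e\int_MV\,d\mu,\qquad C_1=16\Lambda B\sigma .
\end{equation}
The integral on the right of these inequalities is
\begin{equation}\label{energy}
\int_MV\,d\mu=\|w\|^2_{L^2(\nu_\psi)}-\|Qw\|_2^2 .
\end{equation}

By \eqref{poincare} and \eqref{energy}, the norm of $Q$ on functions of mean zero is at most $(1+\kappa\e)^{-1/2}$. The same is true of its adjoint. So every admissible $P$ satisfies
\begin{equation}\label{gap}
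\|Pf\|_2\le(1+\kappa\e)^{-1}\|f\|_2\qquad\text{if }\int_Mf\,d\mu=0 .
\end{equation}
In view of \eqref{linear}, this proves \eqref{A}.

\medskip
{\it Step 3. The $L^\infty$ bound.}

From here on $\e\le1$. We first need a rough bound for one step. Let $v(s)=m(B(x,s))$. Applying the second inequality in \eqref{iso} to cut-off functions of balls, we see that $v^{(n-1)/n}\le\sigma v'$ for almost every $s$ with $v(s)<\frac12$. Consequently
\[
\mu(B(x,s))\ge\Lambda^{-1}v(s)\ge\Lambda^{-1}\min\Big\{\frac12,\Big(\frac s{n\sigma}\Big)^n\Big\}.
\]
The function $\ln p(\cdot,y)$ is $2L/\e$-Lipschitz. Thus for every $x$ and $y$,
\[
\int_Mp(\cdot,y)\,d\mu\ge e^{-2}p(x,y)\,\mu(B(x,\e/L))\ge C^{-1}\e^np(x,y).
\]
By the formula for $Q^*$, this shows that
\begin{equation}\label{onestep}
\|Pf\|_\infty\le\sup|Q^*f|\le C\e^{-n}\|f\|_1 .
\end{equation}

Now let $T_1,T_2,\dots$ be any sequence of admissible operators. Take a bounded function $f_0$ with mean zero and $\|f_0\|_1\le1$, and put
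\[
f_j=T_jf_{j-1},\qquad a_j=\|f_j\|_2^2 .
\]
Each $f_j$ has mean zero and $\|f_j\|_1\le1$. Write $T_j=QQ^*$ and apply \eqref{sobolev} and \eqref{energy} to $w=Q^*f_{j-1}$. Then $G=f_j$ and $\|w\|^2_{L^2(\nu_\psi)}\le a_{j-1}$. Together with H\"older's inequality this yields
\begin{equation}\label{nash}
a_j^{1+1/n}\le\|f_j\|_{2^\sharp}^2\,\|f_j\|_1^{2/n}\le\frac{C_1}\e\,(a_{j-1}-a_j).
\end{equation}
We claim that for a suitable $C_2\ge2^{n+1}C_1$,
\begin{equation}\label{decay}
a_j\le b_j:=\Big(\frac{C_2}{j\e}\Big)^n,\qquad j\ge1 .
\end{equation}
For $j=1$ this follows from \eqref{onestep} and $a_1\le\|f_1\|_\infty\|f_1\|_1$. If $j\ge2$ and $a_j>b_j$, then \eqref{nash} implies
\[
a_{j-1}>b_j\Big(1+\frac{C_2}{C_1j}\Big)\ge b_j\Big(1+\frac{2^n}{j-1}\Big)\ge b_j\Big(1+\frac1{j-1}\Big)^n=b_{j-1}.
\]
So \eqref{decay} follows by induction.

Let $\Pi f=\int f\,d\mu$. Since $(T_j\cdots T_1-\Pi)f=T_j\cdots T_1(f-\Pi f)$, estimate \eqref{decay} gives
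\[
\|T_j\cdots T_1-\Pi\|_{1\to2}\le2\,b_j^{1/2}.
\]
The adjoint of a product of admissible operators is again such a product. Hence the norm $\|\cdot\|_{2\to\infty}$ obeys the same bound.

For $k\ge3$, we split $T_k\cdots T_1-\Pi=(T_k-\Pi)\cdots(T_1-\Pi)$ into three blocks. The two outer blocks have length $j=\lfloor k/3\rfloor\ge k/5$, and we use the bounds just proved on them. The middle block has length at least $k/3$, and on it we use \eqref{gap}. The result is
\begin{equation}\label{ultra}
\|T_k\cdots T_1-\Pi\|_{1\to\infty}\le C(k\e)^{-n}e^{-k\e/C}.
\end{equation}
For $k=1,2$ this follows from \eqref{onestep}. By \eqref{linear} we may apply \eqref{ultra} to $r_0-1$, which proves \eqref{B}.

\medskip
{\it Step 4. Contraction of the oscillation.}

The transforms \eqref{transform} are continuously differentiable in the supremum norm. The derivative of $\varphi\mapsto\varphi^c$ at $\varphi_j$ in the direction $f$ is
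\[
-\frac{\int_Mf\,e^{(\varphi_j-c)/\e}d\mu}{\int_Me^{(\varphi_j-c)/\e}d\mu}=-\frac{Q_j^*(r_jf)}{w_j},
\]
and the derivative of $\psi\mapsto\psi^c$ at $\psi_j$ is $-Q_j$. So the derivative of $S$ at $\varphi_j$ is
\begin{equation}\label{R}
R_jf=Q_j\Big(\frac{Q_j^*(r_jf)}{w_j}\Big).
\end{equation}
This operator is positive and fixes the constants. Hence $\osc(R_jf)\le\osc f$, and $S$ does not increase Hilbert's distance.

Choose a positive integer $\ell\le C/\e$ such that the right side of \eqref{ultra} is at most $\frac1{50}$ for all $k\ge\ell$. Applying \eqref{ultra} to $r_0$, which has $\|r_0\|_1=1$, we obtain
\begin{equation}\label{near1}
|r_j-1|\le\tfrac1{50},\qquad j\ge\ell .
\end{equation}
This holds at every point, because admissible operators take values in the continuous functions.

Fix $x\in M$ and consider the Markov chain
\[
x_{2\ell}=x,\ \ y_{2\ell-1},\ \ x_{2\ell-1},\ \ \dots,\ \ y_\ell,\ \ x_\ell ,
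\]
in which $y_j$ is drawn from the kernel of $Q_j$ at $x_{j+1}$, and $x_j$ from the kernel of $Q_j^*$ at $y_j$. By \eqref{R},
\[
P_{2\ell-1}\cdots P_\ell f(x)=\E\,f(x_\ell),\qquad R_{2\ell-1}\cdots R_\ell f(x)=\E\,[Zf(x_\ell)],\qquad
Z=\prod_{j=\ell}^{2\ell-1}\frac{r_j(x_j)}{w_j(y_j)} .
\]
In particular $\E Z=1$. Although $Z$ has about $1/\e$ factors, it is close to $1$. Indeed, $r_{j+1}=Q_jw_j$ and Jensen's inequality give
\[
\E\ln w_j(y_j)\le\E\ln r_{j+1}(x_{j+1}).
\]
The resulting bound for $-\E\ln Z$ telescopes, and by \eqref{near1},
\[
-\E\ln Z\le\ln r_{2\ell}(x)-\E\ln r_\ell(x_\ell)\le\ln\frac{51}{49}.
\]
By Pinsker's inequality, $\E|Z-1|\le(2\ln\frac{51}{49})^{1/2}<\frac3{10}$. If $|f|\le1$, this and \eqref{ultra} show that
\[
|R_{2\ell-1}\cdots R_\ell f(x)-\Pi f|\le\E|Z-1|+|P_{2\ell-1}\cdots P_\ell f(x)-\Pi f|\le\frac3{10}+\frac1{50}<\frac12 .
\]
As $x$ was arbitrary, $R_{2\ell-1}\cdots R_\ell$ reduces oscillations by at least one half. So does $R_{2\ell-1}\cdots R_0$, which is the derivative of $S^{2\ell}$ at $\varphi_0$. The number $\ell$ does not depend on the starting point. We may therefore integrate along the segment from $\varphi_0$ to $\tilde\varphi_0$ to get
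\[
\osc(S^{2\ell}\varphi_0-S^{2\ell}\tilde\varphi_0)\le\tfrac12\osc(\varphi_0-\tilde\varphi_0).
\]
For general $k$ we obtain the factor $2^{-\lfloor k/(2\ell)\rfloor}\le2e^{-k\e/C}$. This proves \eqref{C}.
\end{proof}

\noindent{\it Remark.} In computations $\mu$ is replaced by a finitely supported measure $\mu'$. Suppose $\mu'$ is the image of $\mu$ under a map $\Theta:M\to M$ with $d(\Theta x,x)\le\e/L$. Then $e^{-2}p_x\le p_{\Theta x}\le e^2p_x$. By \eqref{poincare} and \eqref{energy},
\[
\Var_{\nu_\psi}(w)\le\Big(1+\frac1{\kappa\e}\Big)\int_MV\,d\mu ,
\]
and each side changes by a factor of at most $e^2$ when $\mu$ is replaced by $\mu'$. Step 1 is valid for any first marginal. So \eqref{A} holds for $\mu'$ with the factor $1-e^{-4}\kappa\e/(1+\kappa\e)$, regardless of the number of points.

\section{proof of Theorem \ref{thmulti}}

\begin{proof}
As in \cite{Ca,CDV}, we combine a growth estimate for $J$ with the gain made during one sweep. Measuring the marginals in the Hellinger distance lets us do this with a single power of $\e$.

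Let $\pi_u$ be the probability measure proportional to $e^{(u_0+\dots+u_N-c)/\e}\mu_0\otimes\dots\otimes\mu_N$, and let $\pi_u^i$ be its marginals. The functional $J$ is concave, and its derivative in $u_i$ is $\mu_i-\pi_u^i$. Each replacement maximizes $J$ in one variable. Since $c$ is bounded, $J$ has a bounded maximizer $u^*$ with $u_i^*=(\sum_{j\ne i}u_j^*)^c$ for all $i$; see \cite{CL}. Below, $u$ denotes the iterate at the end of sweep $k+1$, and $v_i=u_i^*-u_i$.

\medskip
{\it Step 1. The gap controls the potentials.}

We claim that
\begin{equation}\label{growth}
\Var_{\mu_i}(v_i)\le8\Gamma\delta_k,\qquad \osc v_i\le2LD,\qquad 1\le i\le N .
\end{equation}
Fix $i$, and regard the remaining variables as a single variable with law $\hat\mu=\bigotimes_{j\ne i}\mu_j$. Let $U$ be the sum of the other potentials at the moment when the $i$-th one is replaced, and let $U^*=\sum_{j\ne i}u_j^*$. For $s\in\R$ put
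\[
U_s=U^*+s(U-U^*),\qquad \phi_s=U_s^c,\qquad I(s)=\int\phi_s\,d\mu_i+\int U_s\,d\hat\mu .
\]
Then $\phi_0=u_i^*$ and $\phi_1=u_i$. Each $\phi_s$ is $L$-Lipschitz, which gives the second part of \eqref{growth}.

Every $I(s)$ is a value of $J$, and $I(0)=\sup J$. Hence $I'(0)=0$. Moreover $I(1)$ is the value of $J$ at some moment of the sweep, so
\begin{equation}\label{taylor}
-\int_0^1(1-s)I''(s)\,ds=I(0)-I(1)\le\delta_k .
\end{equation}
In the notation of Step 2 of Section 2, with $\psi=U_s$ and $w=U-U^*$, we have $\partial_s\phi_s=-G$ and $\partial_s^2\phi_s=-V/\e$. Thus \eqref{poincare} says that $\kappa\Var_{\mu_i}(\partial_s\phi_s)\le-I''(s)$. By \eqref{taylor},
\begin{equation}\label{half}
\Var_{\mu_i}(\phi_{1/2}-\phi_0)\le\frac12\int_0^{1/2}\Var_{\mu_i}(\partial_s\phi_s)\,ds\le\frac{\delta_k}\kappa .
\end{equation}

The weight in \eqref{taylor} vanishes at $s=1$, so we treat the second half of the interval differently. Since $\phi_s(x)$ is concave in $s$, the function $\beta=2\phi_{1/2}-\phi_0-\phi_1$ is nonnegative. It satisfies $\osc\beta\le4LD$ and
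\[
\int\beta\,d\mu_i=2I(\tfrac12)-I(0)-I(1)\le I(0)-I(1)\le\delta_k .
\]
Therefore $\Var_{\mu_i}(\beta)\le\int(\beta-\inf\beta)^2d\mu_i\le4LD\,\delta_k$. As $v_i=\beta-2(\phi_{1/2}-\phi_0)$, this and \eqref{half} prove \eqref{growth}.

\medskip
{\it Step 2. The gain in one sweep.}

Let $d_H$ be the Hellinger distance, that is, the $L^2$ distance between the square roots of two densities. Its square is at most the relative entropy, and it does not increase under passage to marginals.

Replacing the $i$-th potential multiplies the current measure $\pi$ by $d\mu_i/d\pi^i$. The new measure $\pi'$ has $i$-th marginal $\mu_i$, and $J$ increases by
\[
\e\int\ln\frac{d\mu_i}{d\pi^i}\,d\mu_i=\e\int\ln\frac{d\pi'}{d\pi}\,d\pi'\ge\e\,d_H^2(\pi',\pi).
\]
At most $N$ replacements follow in the same sweep. By the triangle and Cauchy--Schwarz inequalities,
\begin{equation}\label{hell}
d_H(\pi_u^i,\mu_i)\le\eta:=\Big(\frac{N(\delta_k-\delta_{k+1})}\e\Big)^{1/2},\qquad 1\le i\le N .
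\end{equation}
Also $\pi_u^0=\mu_0$, because $u_0$ is replaced last.

Let $r=d\pi_u^i/d\mu_i$ and $\bar v_i=v_i-\int v_i\,d\mu_i$. From $1-r=2(1-\sqrt r)-(1-\sqrt r)^2$, \eqref{growth} and \eqref{hell}, we deduce
\[
\int v_i\,d(\mu_i-\pi_u^i)=\int\bar v_i\,(1-r)\,d\mu_i\le2\eta\sqrt{8\Gamma\delta_k}+2LD\eta^2 .
\]
By the concavity of $J$ and Young's inequality,
\[
\delta_{k+1}\le\sum_{i=1}^N\int v_i\,d(\mu_i-\pi_u^i)\le\frac{\delta_k}2+18N^2\Gamma\eta^2
=\frac{\delta_k}2+\frac{18N^3\Gamma}\e\,(\delta_k-\delta_{k+1}).
\]
This is equivalent to $\delta_k\le(2+36N^3\Gamma/\e)(\delta_k-\delta_{k+1})$, and the theorem follows.
\end{proof}

\section{appendix}

We collect the geometric estimates used for Theorem \ref{thmain}. Here $M$ is closed, $\Ric\ge-K$, the diameter is at most $D$, and $C=C(n,K,D)$.

By the isoperimetric inequalities of Gallot \cite{Ga}, the normalized perimeter of a smooth domain $E$ with $m(E)\le\frac12$ is at least $C^{-1}m(E)^{(n-1)/n}$. When $K=0$ it is also at least $\frac2D\,m(E)$. The coarea formula turns these statements into \eqref{iso}, with $\sigma=h^{-1}=C$ in general and with $h=2/D$ when $K=0$.

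For $c=\frac12d^2$, the Laplacian comparison theorem gives \eqref{H} with $L=D$ and $A=n+D\sqrt{(n-1)K}$.

For the heat kernel cost we use two classical gradient estimates.

\begin{theorem}[Li--Yau \cite{LY}, Hamilton \cite{Ha}]
Let $u$ be a positive solution of $\partial_tu=\Delta u$ on $M\times(0,\infty)$. For every $\alpha>1$,
\begin{equation}\label{LY}
|\nabla\ln u|^2-\alpha\,\partial_t\ln u\le\frac{n\alpha^2}{2t}+\frac{n\alpha^2K}{\alpha-1}.
\end{equation}
If moreover $u\le U$ for a constant $U$, then
\begin{equation}\label{Ham}
t|\nabla\ln u|^2\le(1+2Kt)\ln(U/u).
\end{equation}
\end{theorem}

Let $u=H(\cdot,y,\cdot)$ and $t=\e/2\le\frac12$, so that $c(\cdot,y)=-2t\ln u(\cdot,t)$. Integrating \eqref{LY} with $\alpha=2$ along a minimizing geodesic, from time $t/2$ to time $t$, we get for all $x,x'$
\[
\ln\frac{u(x',t/2)}{u(x,t)}\le\frac{D^2}t+n\ln2+nKt\le\frac Ct .
\]
Apply \eqref{Ham} to the solution started at time $t/2$, with $U=\sup u(\cdot,t/2)$. This gives $t^2|\nabla\ln u|^2\le C$. Now use \eqref{LY} with $\alpha=1+t$ and the identity $\partial_t\ln u=\Delta\ln u+|\nabla\ln u|^2$. We obtain
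\[
-\alpha\,\Delta\ln u\le t|\nabla\ln u|^2+\frac{n\alpha^2}t\Big(\frac12+K\Big)\le\frac Ct .
\]
Hence \eqref{H} holds with $L,A\le C$. A sharp form of the last estimate is due to Zhang \cite{Zh}.

Finally we show that the power $n$ in \eqref{B} cannot be lowered in Theorem \ref{thgen}. Let $M$ be the unit ball of $\R^n$, let $\mu=m$ and $c(x,y)=-\langle x,y\rangle$, and let $\nu$ be uniform on $\{0,\pm e_1,\dots,\pm e_n\}$. Start from $\varphi_0(x)=-2|x|$. Up to factors depending only on $n$, the numbers $e^{-\psi_0(y)/\e}$ all equal $\e^n$, and so $e^{\varphi_1(x)/\e}$ equals $\e^ne^{-\max_i|x_i|/\e}$. The contribution of the point $y=0$ to the first marginal then gives
\[
r_1(0)\ge\nu(\{0\})\,\frac{e^{\varphi_1(0)/\e}}{\int_Me^{\varphi_1/\e}\,dm}\ge C(n)^{-1}\e^{-n},
\]
while $\|r_0-1\|_1\le2$.

\end{document}
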